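\documentclass[reqno,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage[pdfborder={0 0 0}]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\BL}{{\sf BL}}
\newcommand{\SL}{{\sf SL}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\lip}{\operatorname{lip}}
\renewcommand{\d}{{\mathrm d}}
\newcommand{\D}{{\mathrm D}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}

\title{Sobolev spaces on warped products with arbitrary base}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the space $W^{1,p}$, $1\le p\le\infty$, on the warped product of two metric measure length spaces. No doubling, Poincar\'e or curvature condition is imposed, and the continuous warping function may vanish on any closed set. We show that:
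\begin{itemize}
\item[-] a function is Sobolev exactly when it lies in the Beppo Levi space and its slices have a common trace on the zero set of the warping function;
\item[-] the trace condition cannot be dropped in general, and there is an exact criterion for it to be redundant;
\item[-] for measures of full support, the warped product has the Sobolev-to-Lipschitz property if and only if both factors have it.
\end{itemize}
The last two results answer two questions of Gigli and Han.
\end{abstract}

\textbf{Keywords}: warped product, Beppo Levi space, Sobolev-to-Lipschitz property.

\textbf{MSC2020}: 46E36, 53C23

\tableofcontents

\section{Introduction}
Let $(Y,\d_Y,\nu)$ and $(X,\d_X,\mu)$ be length spaces equipped with measures, and let $w:Y\to[0,\infty)$ be continuous and not identically zero. The warped product $M=Y\times_wX$, with base $Y$ and fibre $X$, is obtained by giving $Y\times X$ the measure $\nu\otimes\mu$ and the line element $\sqrt{\d y^2+w^2(y)\,\d x^2}$. The fibres over $Z:=\{w=0\}$ collapse to points, as happens at the tip of a cone. The smooth case suggests that the minimal weak upper gradient of a function $f$ on $M$ should be
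\[
|\D f|_w(y,x):=\sqrt{|\D f(\cdot,x)|^2(y)+w^{-2}(y)\,|\D f(y,\cdot)|^2(x)}.
\]
The $L^p$ functions with Sobolev slices and $|\D f|_w\in L^p$ form the Beppo Levi space $\BL^p(M)$. The problem is to compare it with $W^{1,p}(M)$.

For $w\equiv1$ this is the tensorization problem. With $p=2$, equality was proved in \cite{AGS14} for ${\rm RCD}(K,\infty)$ factors, in \cite{APS} for doubling factors with a Poincar\'e inequality (PI spaces), and in \cite{GH} when one factor is an interval. Eriksson-Bique, Rajala and Soultanis proved it when one factor is PI and the other has a $p$-weak differentiable structure \cite{ERS1}, and, for $p=2$, when both are infinitesimally quasi-Hilbertian \cite{ERS2}.

Much less is known when $w$ has zeros. Gigli and Han \cite{GH} considered $p=2$, an interval as base, and $\nu=w_\mm\mathcal L^1$ with $w_\mm$ continuous and vanishing on $Z$. They proved the gradient formula and the inclusions $\BL^2_0\subset W^{1,2}\subset\BL^2$, where $\BL^2_0$ is the closure of the functions vanishing near $\{w_\mm=0\}$. They obtained equality when the zeros of $w_\mm$ are isolated and of at least linear order. They also proved the Sobolev-to-Lipschitz property of $M$ when $w_\mm$ is positive in the interior of the interval and $X$ is a.e.\ locally doubling and `measured-length'. Ghinassi, Giri and Negrini \cite{GGN} extended the inclusions to PI bases, with the gradient formula valid up to a multiplicative constant. Two questions are left open in \cite{GH}: whether $W^{1,2}(M)=\BL^2(M)$ always holds, and whether the Sobolev-to-Lipschitz property by itself passes from $X$ to $M$.

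\bigskip

Our first result, Theorem \ref{thm:warped}, identifies $W^{1,p}(M)$ for every base, every $w$ and every $p\in[1,\infty]$:
\[
W^{1,p}(M)=\big\{f\in\BL^p(M):\ \text{almost all slices $f(\cdot,x)$ have the same trace on $Z$}\big\},
\]
with $|\D f|=|\D f|_w$. No relation between $w$ and $\nu$ is required, and $Z$ may have positive measure.

Theorem \ref{thm:criterion} then gives a necessary and sufficient condition for $W^{1,p}(M)=\BL^p(M)$, in which the fibre matters only through whether it is irreducible. For an interval and $1<p<\infty$ this is an explicit integral test. For instance, if $Y=[0,1]$, $w=t^a$ and $\nu=t^b\,\d t$ with $a,b>0$, and $X$ is a circle, then
\[
W^{1,p}(M)\neq\BL^p(M)\qquad\Longleftrightarrow\qquad ap-1<b<p-1.
\]
Thus the first question has a negative answer. On the other hand, for an irreducible fibre and a locally Lipschitz $w$ equality holds whatever the measure $\nu$ is.

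\medskip

The second question has a positive answer. Let $\SL_p$ be the least $C$ such that every $f\in W^{1,p}$ with $|\D f|\le1$ has a $C$-Lipschitz representative. For measures of full support, Theorem \ref{thm:stl} states that
\[
\SL_p(Y\times_wX)=\max\{\SL_p(Y),\SL_p(X)\}.
\]

\bigskip

The proofs need the Cartesian identity as a local model away from $Z$. The results quoted above do not cover arbitrary factors and exponents, so we prove it first. We keep the scheme of \cite{GH}, which is to average over cells of the base and then interpolate. In between we apply the resolvent of the energy of the base, whose order properties are standard for nonlinear Dirichlet forms \cite{CG}. The interpolation is done on the Freudenthal--Kuhn triangulation, as in the Lov\'asz extension \cite{Lo}. To cross $Z$ we use truncation by almost superharmonic functions, a device from classical potential theory. For the Sobolev-to-Lipschitz property we use an argument of Creutz and Soultanis \cite{CS}. The behaviour of this property under Cartesian products of Dirichlet spaces is studied in \cite{DS}.

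\section{Preliminaries}

\subsection{Metric measure spaces}
A metric measure space $(X,\d,\mu)$ is a separable metric space with a Borel measure which is finite on a neighbourhood of each point. Measurability refers to the completion of $\mu$. We write $\lip f(x):=\limsup_{x'\to x}|f(x')-f(x)|/\d(x,x')$, with value $0$ at isolated points. On a length space, a function with $\lip f\le C$ everywhere is $C$-Lipschitz.

An exponent $p\in[1,\infty]$ is fixed throughout. For $p=\infty$ only the null sets of the measures matter, and we adopt two conventions: measures are replaced by equivalent finite ones, and \emph{convergence in $L^p$} means convergence in $L^1$ with a uniform $L^\infty$ bound.

A \emph{path} is a Lipschitz map $\gamma$ from a compact interval to $X$. Its length is $\ell(\gamma)$, and $\int_\gamma\rho:=\int\rho(\gamma_t)|\dot\gamma_t|\,\d t$. A \emph{curve} is a non-constant path parametrized by arc length on $[0,\ell(\gamma)]$. A property holds for \emph{a.e.\ curve} if there is a Borel $\rho:X\to[0,\infty]$ in $L^p(\mu)$ such that it holds for all curves with $\int_\gamma\rho<\infty$. This is the usual notion given by $p$-modulus. Countably many such properties hold simultaneously for a.e.\ curve, and a.e.\ curve spends zero time in a given null set.

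\subsection{Sobolev functions}
\begin{definition}[Sobolev space]
A measurable $f:X\to\R$ in $L^p(\mu)$ is Newtonian if there is a non-negative $g\in L^p(\mu)$ such that, for a.e.\ curve $\gamma$,
\begin{equation}\label{eq:ug}
f\circ\gamma\ \text{ is absolutely continuous and }\ |(f\circ\gamma)'|\le g\circ\gamma\ \text{ a.e.}
\end{equation}
The space $W^{1,p}(X)\subset L^p(\mu)$ consists of the a.e.\ classes of Newtonian functions. For closed $K\subset X$, the subspace $W^{1,p}_K(X)$ consists of the classes having a Newtonian representative which vanishes at every point of $K$.
\end{definition}
We refer to \cite{Sh,HKST} for background. If $1<p<\infty$, $X$ is complete and $\mu$ is finite on bounded sets, this definition gives the same space and the same minimal gradient as the definition by test plans used in \cite{GH}; see \cite[Theorem 7.4]{AGS13}.

The following facts are read off from \eqref{eq:ug} for every $p\in[1,\infty]$.
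\begin{itemize}
\item[(S1)] Two representatives of one class, each Newtonian or continuous, coincide along a.e.\ curve. The admissible $g$'s are stable under countable infima, so there is an a.e.\ minimal one, $|\D f|$, which depends only on the class.
\item[(S2)] $W^{1,p}_K(X)$ is a vector lattice stable under truncation. The map $f\mapsto|\D f|$ is sublinear and obeys the Leibniz inequality. It is local: $|\D f|=|\D f'|$ a.e.\ on $\{f=f'\}$, and $|\D f|=0$ a.e.\ on each level set of $f$.
\item[(S3)] Restriction to an open set does not change $|\D f|$. If $f,g\in L^p(\mu)$ and $f$ is Sobolev with $|\D f|\le g$ on each member of a countable open cover, then $f\in W^{1,p}(X)$. Indeed, by (S1) the local representatives match along a.e.\ curve.
\item[(S4)] Let $\Psi:X'\to X$ be $L$-Lipschitz with $\Psi_\sharp\mu'\le C\mu$, and let $f$ be Newtonian on $X$. Then $f\circ\Psi$ is Newtonian, and for a.e.\ curve $\gamma$ in $X'$ the path $\sigma=\Psi\circ\gamma$ satisfies $|(f\circ\sigma)'|\le|\D f|(\sigma)|\dot\sigma|$. In particular $|\D(f\circ\Psi)|\le L|\D f|\circ\Psi$.
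\end{itemize}
Every open set is $\{\psi>0\}$ for some Lipschitz Newtonian $\psi\ge0$: take a series of functions $(r_j-\d(\cdot,x_j))^+$ with small positive coefficients.

We shall work with the convex cones
\[
\cC_K(X):=\big\{(f,g)\in W^{1,p}_K(X)\times L^p(\mu):\ |\D f|\le g\big\},\qquad \cC(X):=\cC_\emptyset(X).
\]
\begin{lemma}[Closure]\label{le:closure}
Let $(f_n,g_n)\in\cC_K(X)$, with $f_n\to f\in L^p(\mu)$ a.e.\ and $g_n\to g$ in $L^p$. Then $(f,g)\in\cC_K(X)$.
\end{lemma}
\begin{proof}
Take Newtonian representatives vanishing on $K$. Along a subsequence, $\int_\gamma|g_n-g|\to0$ for a.e.\ curve, by Fuglede's lemma if $p<\infty$ and by dominated convergence if $p=\infty$. So for a.e.\ curve the functions $f_n\circ\gamma$ are equicontinuous and converge a.e., hence everywhere, and the increments of the limit are bounded by the integral of $g\circ\gamma$. The function equal to $\lim f_n$ where this exists in $\R$, and to $0$ elsewhere, is the required representative.
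\end{proof}

\begin{lemma}[Slices and averages]\label{le:average}
Let $(S,\sigma)$ be a finite measure space, let $f,k$ be measurable on $S\times X$, and write $f_s=f(s,\cdot)$, $k_s=k(s,\cdot)$.
\begin{itemize}
\item[i)] If $f_s\in W^{1,p}(X)$ for a.e.\ $s$, then $|\D f_s|(x)$ has a jointly measurable version.
\item[ii)] Let $s\mapsto\|f_s\|_p+\|k_s\|_p$ be integrable, and essentially bounded if $p=\infty$. Then $(f_s,k_s)\in\cC_K(X)$ for a.e.\ $s$ if and only if $\big(\int_Qf_s\,\d\sigma,\int_Qk_s\,\d\sigma\big)\in\cC_K(X)$ for every measurable $Q\subset S$.
\end{itemize}
\end{lemma}
\begin{proof}
Put $\bar p=p$ if $p<\infty$ and $\bar p=1$ otherwise. For $p<\infty$, Lemma \ref{le:closure} shows that $\cC_K(X)$ is closed in the separable Banach space $L^{\bar p}\times L^{\bar p}$. For $p=\infty$ the same holds for its intersection with each ball $\{\|f\|_\infty+\|g\|_\infty\le L\}$.

(i) For non-negative $\varphi\in(L^{\bar p})^*$, the set $\{u\in W^{1,p}(X):\int\varphi|\D u|\,\d\mu<c\}$ is the projection of the Borel set $\{(u,g)\in\cC(X):\int\varphi g\,\d\mu<c\}$. It is therefore analytic, hence universally measurable. Thus $s\mapsto|\D f_s|\in L^{\bar p}$ is weakly measurable. By Pettis' theorem it is strongly measurable, which gives the claim.

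(ii) A closed convex subset of a separable Banach space is a countable intersection of closed half-spaces. An integrable map takes almost all its values in a closed half-space if and only if all its means lie there.
\end{proof}

\subsection{Product spaces}
The Cartesian product of $(Y,\d_Y,\nu)$ and $(X,\d_X,\mu)$ carries the distance $\sqrt{\d_Y^2+\d_X^2}$ and the measure $\nu\otimes\mu$. For $f:Y\times X\to\R$ put $f^{(x)}=f(\cdot,x)$ and $f^{(y)}=f(y,\cdot)$. We say that $f$ has \emph{Sobolev slices} if $f^{(x)}\in W^{1,p}(Y)$ for a.e.\ $x$ and $f^{(y)}\in W^{1,p}(X)$ for a.e.\ $y$. In this case we set
\[
|\D_Yf|(y,x):=|\D f^{(x)}|(y),\qquad|\D_Xf|(y,x):=|\D f^{(y)}|(x).
\]
For measurable $f$ these functions are measurable by Lemma \ref{le:average}(i).

For warped products we always make the following assumption.
\begin{assumption}
$Y$ and $X$ are complete length spaces with non-zero measures, and $w:Y\to[0,\infty)$ is continuous. We put $Z:=\{w=0\}$ and assume that $\Omega:=Y\setminus Z$ is not empty. If $Z\ne\emptyset$, we assume $\mu(X)<\infty$ and normalize $\mu(X)=1$.
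\end{assumption}
\begin{definition}[Warped product]
The pseudo-distance $\d_w$ between two points of $Y\times X$ is the infimum of
\[
\int\sqrt{|\dot\beta_t|^2+w^2(\beta_t)|\dot\alpha_t|^2}\,\d t
\]
over the paths $(\beta,\alpha)$ joining them. The warped product $M=Y\times_wX$ is the associated metric quotient, equipped with the image $\mm$ of $\nu\otimes\mu$.
\end{definition}
In the notation of \cite{GH}, $w=w_\d$ and $\nu=w_\mm\mm_Y$. As in that paper, the finiteness of $\mu$ serves to make $\mm$ locally finite.

\begin{lemma}\label{le:geometry}
We have
\begin{equation}\label{eq:dist}
\d_Y(y,y')\le\d_w\big((y,x),(y',x')\big)\le\d_Y(y,y')+w(y)\,\d_X(x,x').
\end{equation}
The space $M$ is the disjoint union of a copy of $Z$ and of the open set $M_0:=\Omega\times X$, which carries the product topology. For every $\eps>0$, each $(y_0,x_0)\in M_0$ has a neighbourhood on which
\begin{equation}\label{eq:freeze}
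(1+\eps)^{-1}\d_0\le\d_w\le(1+\eps)\d_0,\qquad\text{where }\ \d_0:=\sqrt{\d_Y^2+w^2(y_0)\d_X^2}.
\end{equation}
\end{lemma}
\begin{proof}
The bounds \eqref{eq:dist} follow from the definition. Choose $r>0$ such that $w/w(y_0)$ lies between $(1+\eps)^{-1}$ and $1+\eps$ on $B_{4r}(y_0)$. On $B_r(y_0)\times X$ we then have
\[
\min\{r,(1+\eps)^{-1}\d_0\}\le\d_w\le(1+\eps)\d_0.
\]
For the lower bound, distinguish whether or not $\beta$ leaves $B_{4r}(y_0)$. For the upper bound, take $\beta$ and $\alpha$ almost minimizing and of constant speed. All the claims follow.
\end{proof}
By construction $M$ is a length space. It is also complete. Indeed, if $(y_n,x_n)$ is Cauchy then $y_n\to y$. If $y\in Z$ the sequence converges by \eqref{eq:dist}, and otherwise $(x_n)$ is Cauchy by the last display.

We identify functions on $M$ with functions on $Y\times X$ which do not depend on $x$ when $y\in Z$. If $\mu$ is finite, (S4) applies to the projection $M\to Y$. Hence a Newtonian function $u$ on $Y$ is also Newtonian on $M$, with gradient at most $|\D u|$.

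\section{The results}

\subsection{Cartesian product}
In this section $Y$ and $X$ are arbitrary metric measure spaces.
\begin{definition}[The space $\BL^p(Y\times X)$]
This is the space of $f\in L^p(\nu\otimes\mu)$ with Sobolev slices such that $|\D f|_c:=\sqrt{|\D_Yf|^2+|\D_Xf|^2}$ is in $L^p(\nu\otimes\mu)$.
\end{definition}
We want to identify this space with $W^{1,p}(Y\times X)$. By (S3) the question can be localized to products of open sets of finite measure, so in the proofs we assume that $\nu$ and $\mu$ are probability measures.

The first inclusion is known for $1<p<\infty$, see \cite{AGS14,ERS2}. The proof below covers the endpoints too.
\begin{proposition}\label{prop:lower}
If $f\in W^{1,p}(Y\times X)$, then $f\in\BL^p(Y\times X)$ and $|\D f|_c\le|\D f|$ a.e.
\end{proposition}
\begin{proof}
Take $f$ Newtonian, a Borel function $f_0$ equal to $f$ outside a Borel null set, and a finite Borel representative $g$ of $|\D f|$. Choose a Borel $\rho\in L^p$ such that \eqref{eq:ug} holds whenever $\int_\gamma\rho<\infty$. We may assume that $\rho\ge|f_0|+g$ and that $\rho=\infty$ on the null set above.

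If $\rho^{(x)}\in L^p(\nu)$, then $f^{(x)}$ is Newtonian with $|\D f^{(x)}|\le g^{(x)}$. The same holds in the other variable. Hence $f\in\BL^p(Y\times X)$, and $|\D_Yf|$ has a Borel representative $g_Y$ with $0\le g_Y\le g$.

The function $r(x):=\|\rho^{(x)}\|_{L^p(\nu)}$ is in $L^p(\mu)$. Thus a.e.\ curve $\alpha:[0,\ell]\to X$ has the following two properties. First, $r\circ\alpha$ is integrable, and essentially bounded if $p=\infty$. Second, $|\D f^{(\alpha_t)}|=g_Y(\cdot,\alpha_t)$ for a.e.\ $t$. Fix such a curve and define the Borel functions
\[
\begin{split}
h(y,t)&:=\min\Big\{g(y,\alpha_t),\ \limsup_{n\to\infty}n\,|f_0(y,\alpha_{t+1/n})-f_0(y,\alpha_t)|\Big\},\\
k(y,t)&:=\sqrt{g^2(y,\alpha_t)-h^2(y,t)}.
\end{split}
\]
By Minkowski's inequality, $\bar\rho(y):=\int_0^\ell\rho(y,\alpha_t)\,\d t$ is in $L^p(\nu)$. Whenever $\bar\rho(y)<\infty$, the function $t\mapsto f(y,\alpha_t)$ is absolutely continuous and equals $f_0(y,\alpha_t)$ a.e., and the modulus of its derivative is $h(y,t)$ a.e.

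Let $\beta$ be a curve in $Y$ with $\int_\beta\bar\rho<\infty$. Then $\rho(\beta_s,\alpha_t)$ is integrable on the rectangle $[0,\ell(\beta)]\times[0,\ell]$, and hence on almost every segment in any given direction. The map $(s,t)\mapsto(\beta_s,\alpha_t)$ sends unit speed segments to curves. Therefore $F(s,t):=f(\beta_s,\alpha_t)$ belongs to the classical space $W^{1,1}$ of the rectangle, and $|\partial_eF|\le g(\beta_s,\alpha_t)$ a.e.\ for every unit vector $e$. Thus $|\nabla F|\le g(\beta_s,\alpha_t)$. Since $|\partial_tF|=h(\beta_s,t)$, we get
\begin{equation}\label{eq:rectangle}
|\partial_sF|(s,t)\le k(\beta_s,t)\qquad\text{a.e.}
\end{equation}

For Borel $J\subset[0,\ell]$, the function $\int_Jf_0(\cdot,\alpha_t)\,\d t$ is in $W^{1,p}(Y)$ by Lemma \ref{le:average}(ii). As \eqref{eq:rectangle} holds for a.e.\ curve $\beta$, its gradient is at most $\int_Jk(\cdot,t)\,\d t$. The converse implication in Lemma \ref{le:average}(ii) now gives $g_Y(y,\alpha_t)\le k(y,t)$ a.e. Equivalently,
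\[
h(y,t)\le l(y,\alpha_t)\quad\text{for a.e.\ }(y,t),\qquad\text{where }\ l:=\sqrt{g^2-g_Y^2}.
\]

We repeat the argument in the other variable. For Borel $Q\subset Y$, the function $\int_Qf_0(y,\cdot)\,\d\nu(y)$ is in $W^{1,p}(X)$. Its distributional derivative along $\alpha$ is bounded by $\int_Qh(y,t)\,\d\nu(y)\le\int_Ql(y,\alpha_t)\,\d\nu(y)$. This holds for a.e.\ curve $\alpha$, so its gradient is at most $\int_Ql(y,\cdot)\,\d\nu(y)$. Lemma \ref{le:average}(ii) yields $|\D_Xf|\le l$.
\end{proof}

For the other inclusion we use an integrand $\Phi:[0,\infty)\to[0,\infty]$ of the following form:
\begin{itemize}
\item[-] if $1<p<\infty$, $\Phi(t)=t^p$;
\item[-] if $p=1$, $\Phi$ is finite, convex, strictly increasing and superlinear, with $\Phi(0)=0$;
\item[-] if $p=\infty$, $\Phi(t)=t$ on some interval $[0,L]$ and $\Phi=\infty$ beyond it.
\end{itemize}
On a probability space, a bound on $\int\Phi(g_n)$ gives weak compactness in $L^p$, or in $L^1$ if $p=\infty$. By the lemmas of Mazur and Fatou, suitable convex combinations of $g_n,g_{n+1},\dots$ then converge in $L^p$ to some $g$ with
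\begin{equation}\label{eq:mazur}
\int\Phi(g)\le\limsup_{n\to\infty}\int\Phi(g_n).
\end{equation}
On $L^\infty(\nu)$ define the convex functional $E(u):=\int\Phi(|\D u|)\,\d\nu$, with $E(u)=\infty$ if $u\notin W^{1,p}(Y)$.

\begin{lemma}[Resolvent]\label{le:resolvent}
Let $\tau>0$. For $v\in L^\infty(\nu)$, the functional $u\mapsto\tau E(u)+\|u-v\|_2^2$ has a unique minimizer $Rv$ in $L^\infty(\nu)$. Moreover
\[
v\le v'\ \Rightarrow\ Rv\le Rv',\qquad R(v+c)=Rv+c\quad(c\in\R),\qquad\int Rv\,\d\nu=\int v\,\d\nu.
\]
\end{lemma}
\begin{proof}
After truncation, a minimizing sequence is bounded by $\|v\|_\infty$. It is Cauchy in $L^2$ by convexity and the parallelogram identity, and its limit is a minimizer by \eqref{eq:mazur} and Lemma \ref{le:closure}. Uniqueness follows from strict convexity. The last two properties follow from $E(u+c)=E(u)$.

Let $v\le v'$, $u=Rv$ and $u'=Rv'$. Locality gives $E(u\wedge u')+E(u\vee u')=E(u)+E(u')$, and
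\[
(u\wedge u'-v)^2+(u\vee u'-v')^2-(u-v)^2-(u'-v')^2=2(u-u')^+(v-v')\le0.
\]
Hence $u\wedge u'$ is also a minimizer for $v$, so $u\le u'$.
\end{proof}

\begin{proposition}[Approximation in energy]\label{prop:approx}
Let $f\in\BL^p(Y\times X)$ be bounded, and assume that $e_Y:=\int\Phi(|\D_Yf|)$ and $e_X:=\int\Phi(|\D_Xf|)$ are finite. For every $\tau>0$ there are a Newtonian function $F$ on $Y\times X$ and non-negative $G_Y,G_X\in L^p$ such that:
\begin{itemize}
\item[i)] $|\D_YF|\le G_Y$, $|\D_XF|\le G_X$, and for a.e.\ curve $\gamma=(\beta,\alpha)$ in $Y\times X$
\[
|(F\circ\gamma)'|\le G_Y(\gamma)|\dot\beta|+G_X(\gamma)|\dot\alpha|\qquad\text{a.e.};
\]
\item[ii)] $\int\Phi(G_X)\le e_X$ and $\int\Phi(G_Y)\le e_Y+4\tau$;
\item[iii)] $\|F-f\|_2\le2\tau+\sqrt{\tau e_Y+4\tau^2}$.
\end{itemize}
\end{proposition}
\begin{proof}
\textbf{Step 1: averages over cells.} For a Borel partition $Q_1,\dots,Q_N$ of $Y$ into sets of positive measure, put
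\[
V_i(x):=\frac1{\nu(Q_i)}\int_{Q_i}f(y,x)\,\d\nu(y),\qquad a_i(x):=\frac1{\nu(Q_i)}\int_{Q_i}|\D_Xf|(y,x)\,\d\nu(y).
\]
By martingale convergence we can choose the partition so that
\begin{equation}\label{eq:cells}
\Big\|f-\sum_i1_{Q_i}(y)V_i(x)\Big\|_{L^2(\nu\otimes\mu)}\le\tau.
\end{equation}
By Lemma \ref{le:average}(ii), $(V_i,a_i)\in\cC(X)$. Fix bounded Newtonian representatives and let $V=(V_1,\dots,V_N)$.

\textbf{Step 2: interpolation of the resolvent.} For $k\in(\tau\Z)^N$ let $u_k$ be a bounded Newtonian representative of $R(\sum_ik_i1_{Q_i})$. For $\xi\in\R^N$ and $\theta\in\R$ let $[\xi]_\theta$ be the vector with entries $\tau\lfloor\xi_i/\tau+\theta\rfloor$. For $\theta\in[0,1]$ these entries differ from those of $\xi$ by at most $\tau$, and $\int_0^1[\xi]_\theta\,\d\theta=\xi$. Define
\[
T(y,\xi):=\int_0^1u_{[\xi]_\theta}(y)\,\d\theta=\sum_kh_k(\xi)u_k(y),\qquad h_k(\xi):=\mathcal L^1\{\theta\in[0,1]:[\xi]_\theta=k\}.
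\]
The $h_k$ form a locally finite Lipschitz partition of unity. Prescribing the integer parts of the numbers $\xi_i/\tau$ and the order of their fractional parts, and taking closures, we tile $\R^N$ by simplices $\Delta$ on which all the $h_k$ are affine.

Let $c_i^\Delta(y)$ be the slope of $T(y,\cdot)$ on $\Delta$ in the $i$-th variable. We claim that
\begin{equation}\label{eq:stochastic}
c_i^\Delta\ge0\quad\text{and}\quad\sum_ic_i^\Delta=1\quad\nu\text{-a.e.},\qquad\int c_i^\Delta\,\d\nu=\nu(Q_i).
\end{equation}
These correspond to the three properties in Lemma \ref{le:resolvent}. First, for a.e.\ $y$ the function $T(y,\cdot)$ is non-decreasing in each variable. Second, $u_{[\xi]_{\theta+1}}=u_{[\xi]_\theta}+\tau$ a.e., so that for a.e.\ $y$ and all $\xi,c$
\[
T\big(y,\xi+(c,\dots,c)\big)=\int_{c/\tau}^{1+c/\tau}u_{[\xi]_\theta}(y)\,\d\theta=T(y,\xi)+c.
\]
Third, $\int T(y,\xi)\,\d\nu(y)=\sum_i\nu(Q_i)\xi_i$.

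\textbf{Step 3: the approximating function.} Enumerate the simplices and let $\Delta(x)$ be the first one containing $V(x)$. Put $F(y,x):=T(y,V(x))$ and
\[
G_Y(y,x):=\sum_kh_k(V(x))|\D u_k|(y),\qquad G_X(y,x):=\sum_i|c_i^{\Delta(x)}(y)|\,a_i(x).
\]
Only finitely many $k$ and $\Delta$ occur, because $V$ is bounded. By (S4), for a.e.\ curve $\gamma=(\beta,\alpha)$ the functions $u_k\circ\beta$ and $V_i\circ\alpha$ are absolutely continuous, with derivatives bounded by $|\D u_k|(\beta)|\dot\beta|$ and $a_i(\alpha)|\dot\alpha|$. So $F\circ\gamma$ is absolutely continuous. On the set $\{t:V(\alpha_t)\in\Delta\}$ each $h_k(V\circ\alpha)$ agrees with an affine function of $V\circ\alpha$, and hence has the same derivative a.e.\ there. Consequently
\[
(F\circ\gamma)'=\sum_kh_k(V(\alpha))\,(u_k\circ\beta)'+\sum_ic_i^{\Delta(\alpha)}(\beta)\,(V_i\circ\alpha)'\qquad\text{a.e.}
\]
This formula, and the same computation with one variable fixed, prove (i).

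\textbf{Step 4: the estimates.} By \eqref{eq:stochastic} and two applications of Jensen's inequality, for a.e.\ $x$ we have
\[
\int\Phi(G_X(y,x))\,\d\nu(y)\le\sum_i\nu(Q_i)\Phi(a_i(x))\le\int\Phi(|\D_Xf|(y,x))\,\d\nu(y).
\]
This gives the first bound in (ii).

Put $v_{x,\theta}:=\sum_i([V(x)]_\theta)_i1_{Q_i}$. By \eqref{eq:cells}, $\iint_0^1\|v_{x,\theta}-f^{(x)}\|_2^2\,\d\theta\,\d\mu\le4\tau^2$. Using $f^{(x)}$ as a competitor in the definition of $Rv_{x,\theta}$ and integrating, we get
\[
\iint_0^1\Big(\tau E(Rv_{x,\theta})+\|Rv_{x,\theta}-v_{x,\theta}\|_2^2\Big)\,\d\theta\,\d\mu(x)\le\tau e_Y+4\tau^2.
\]
Since $F^{(x)}=\int_0^1Rv_{x,\theta}\,\d\theta$ and $G_Y^{(x)}=\int_0^1|\D Rv_{x,\theta}|\,\d\theta$, Jensen's inequality gives the second bound in (ii), and also (iii).
\end{proof}

\begin{theorem}\label{thm:cartesian}
For every $p\in[1,\infty]$ we have $W^{1,p}(Y\times X)=\BL^p(Y\times X)$, with $|\D f|=|\D f|_c$ a.e.
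\end{theorem}
\begin{proof}
By Proposition \ref{prop:lower} it suffices to show that $(f,|\D f|_c)\in\cC(Y\times X)$ for $f\in\BL^p(Y\times X)$. By truncation and Lemma \ref{le:closure} we may assume that $f$ is bounded. Choose $\Phi$ so that $e_Y,e_X<\infty$; for $p=1$ this is possible by the theorem of de la Vall\'ee Poussin.

Apply Proposition \ref{prop:approx} with $\tau\to0$. Property (i) is stable under convex combinations. Using \eqref{eq:mazur} twice, we obtain triples $(F^n,G_Y^n,G_X^n)$ satisfying (i) such that $F^n\to f$ a.e., $G_Y^n\to G_Y$ and $G_X^n\to G_X$ in $L^p$, and
\[
\int\Phi(G_Y)\le e_Y,\qquad\int\Phi(G_X)\le e_X.
\]
Along a subsequence, these convergences hold on almost every slice. So Lemma \ref{le:closure} gives $|\D_Yf|\le G_Y$ and $|\D_Xf|\le G_X$. Since $\Phi$ is strictly increasing where it is finite, both are equalities. Finally, (i) and the Cauchy--Schwarz inequality give $|\D F^n|\le\sqrt{(G_Y^n)^2+(G_X^n)^2}$, and Lemma \ref{le:closure} on $Y\times X$ concludes the proof.
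\end{proof}

\subsection{Warped product}
We now consider $M=Y\times_wX$.
\begin{definition}[The space $\BL^p(M)$]
This is the space of $f\in L^p(\mm)$ with Sobolev slices such that
\[
|\D f|_w:=\sqrt{|\D_Yf|^2+w^{-2}|\D_Xf|^2}\ \in L^p(\nu\otimes\mu).
\]
Over $Z$, where $f^{(y)}$ is constant, the second term is read as $0$. The norm is $\|f\|_p+\||\D f|_w\|_p$.
\end{definition}
Away from $Z$ it is enough to freeze the warping function, as in \cite{GH}.
\begin{proposition}\label{prop:regular}
If $f\in\BL^p(M)$, then $f\in W^{1,p}(M_0)$ and $|\D f|=|\D f|_w$ a.e.\ on $M_0$.
\end{proposition}
\begin{proof}
Fix $\eps>0$. Cover $M_0$ by countably many products of open sets, on each of which \eqref{eq:freeze} holds and $w$ is within a factor $1+\eps$ of the corresponding $w(y_0)$. On such a set, apply Theorem \ref{thm:cartesian} with the distance $w(y_0)\d_X$ on the second factor, and then (S4) to the identity map in both directions. We find that $f$ is Sobolev there for $\d_w$, with $|\D f|$ within a factor $(1+\eps)^2$ of $|\D f|_w$. Use (S3) and let $\eps\downarrow0$.
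\end{proof}

The next result handles the curves which meet $Z$.
\begin{proposition}\label{prop:zero}
Let $f\in\BL^p(M)$ satisfy $f^{(x)}\in W^{1,p}_Z(Y)$ for a.e.\ $x$. Then $f\in W^{1,p}(M)$.
\end{proposition}
\begin{proof}
We may assume $Z\ne\emptyset$. Treating $f^+$ and $f^-$ separately, we may also assume $f\ge0$. Note that $f=0$ a.e.\ on $Z\times X$.

\textbf{Step 1: the dominated case.} Suppose that $f(y,x)\le\phi(y)$ a.e., where $\phi\ge0$ is Newtonian on $Y$ and vanishes on $Z$. Take a Newtonian representative of $f$ on $M_0$, replace it by $f^+\wedge\phi$, and extend it by $0$ to $Z$. Put $g:=1_{M_0}|\D f|_w$.

For a.e.\ curve $\gamma$ in $M$, the function $g\circ\gamma$ is integrable and $\phi\circ\gamma$ is continuous. Moreover $f\circ\gamma$ is locally absolutely continuous on the relatively open set $\gamma^{-1}(M_0)$, with derivative bounded by $g\circ\gamma$. Since $0\le f\le\phi$, the function $f\circ\gamma$ is continuous, and zero, at each point of $\gamma^{-1}(Z)$. Given $s<t$, split $[s,t]$ at the first and last times at which $\gamma$ is in $Z$, if there are any. This gives $|f(\gamma_t)-f(\gamma_s)|\le\int_s^tg\circ\gamma$. Hence $(f,g)\in\cC(M)$.

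\textbf{Step 2: the case $p=\infty$.} For $L$ large, almost all slices $f^{(x)}$ lie in the set
\[
\{v\in W^{1,\infty}_Z(Y):\ 0\le v\le L,\ |\D v|\le L\}.
\]
This set is stable under finite maxima and, by Lemma \ref{le:closure}, under increasing limits. So it contains its essential supremum $\phi$, and Step 1 applies.

\textbf{Step 3: the case $p<\infty$.} Let $\psi\ge0$ be Newtonian on $Y$ with $\{\psi>0\}=\Omega$. Among the $\phi\in W^{1,p}_Z(Y)$ with $\phi\ge n\psi$, choose $\phi_n$ which minimizes $\int|\D\phi|^p\,\d\nu$ up to an error $1/n$. For a.e.\ $x$ the function $\phi_n\vee f^{(x)}$ is a competitor. By locality,
\[
\int_{\{f^{(x)}>\phi_n\}}|\D\phi_n|^p\,\d\nu\le\int_{\{f^{(x)}>\phi_n\}}|\D f^{(x)}|^p\,\d\nu+\frac1n.
\]
Put $r_n:=1_{\{f>\phi_n\}}|\D\phi_n|$ and integrate in $x$. The sets $\{f>n\psi\}$ decrease to a null set, so
\[
\|r_n\|_p^p\le\int_{\{f>n\psi\}}|\D_Yf|^p\,\d(\nu\otimes\mu)+\frac1n\ \longrightarrow\ 0.
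\]
The functions $f_n:=f\wedge\phi_n$ are in $\BL^p(M)$, converge to $f$ a.e., and satisfy $|\D f_n|_w\le|\D f|_w+r_n$. By Step 1, $(f_n,1_{M_0}(|\D f|_w+r_n))\in\cC(M)$. Lemma \ref{le:closure} concludes the proof.
\end{proof}

We can now identify the Sobolev space.
\begin{theorem}\label{thm:warped}
Let $p\in[1,\infty]$. A function $f$ belongs to $W^{1,p}(M)$ if and only if $f\in\BL^p(M)$ and
\begin{equation}\label{eq:trace}
\text{there is $u\in W^{1,p}(Y)$ such that $f^{(x)}-u\in W^{1,p}_Z(Y)$ for $\mu$-a.e.\ $x$.}
\end{equation}
In this case $|\D f|=|\D f|_w$ a.e.
\end{theorem}
\begin{proof}
Let $f\in\BL^p(M)$ satisfy \eqref{eq:trace}. If $Z=\emptyset$, apply Proposition \ref{prop:regular}. Otherwise $u\in W^{1,p}(M)$, and $f-u\in W^{1,p}(M)$ by Proposition \ref{prop:zero}.

Conversely, let $f$ be Newtonian on $M$, and let $\rho\in L^p(\mm)$ be such that \eqref{eq:ug} holds with $g=|\D f|$ whenever $\int_\gamma\rho<\infty$. Almost all slices of $f$, $g$ and $\rho$ are in $L^p$. By \eqref{eq:dist}, the map $y\mapsto(y,x)$ is isometric and the map $x\mapsto(y,x)$ is $w(y)$-Lipschitz. Hence almost all slices of $f$ are Newtonian, with
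\[
|\D_Yf|\le|\D f|,\qquad|\D_Xf|\le w|\D f|.
\]
Thus $f\in\BL^p(M)$. All the slices $f^{(x)}$ coincide at every point of $Z$, so any Newtonian one can serve as $u$ in \eqref{eq:trace}.

On $M_0$ the gradient formula follows from Proposition \ref{prop:regular} and (S3). On $Z$ we have $f=u$. Locality on $M$ and on $Y$ then gives $|\D f|\le|\D u|=|\D_Yf|\le|\D f|$ a.e.\ on $Z\times X$.
\end{proof}

We turn to the question of when \eqref{eq:trace} is automatic. For the rest of this section we exclude the trivial case in which $\mu$ is concentrated at one point. Call $X$ \emph{irreducible} if every $v\in W^{1,p}(X)$ with $|\D v|=0$ is a.e.\ constant, and put
\[
\mathcal H:=\begin{cases}
\{u\in W^{1,p}(Y):\ u=wg\text{ a.e.\ for some }g\in L^p(\nu)\},&\text{if $X$ is irreducible},\\
\{u\in W^{1,p}(Y):\ u=0\ \ \nu\text{-a.e.\ on }Z\},&\text{otherwise}.
\end{cases}
\]
\begin{theorem}\label{thm:criterion}
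Let $p\in[1,\infty]$. Then $W^{1,p}(M)=\BL^p(M)$ if and only if $\mathcal H\subset W^{1,p}_Z(Y)$.
\end{theorem}
\begin{proof}
Both conditions hold if $Z=\emptyset$, so let $Z\neq\emptyset$ and $\mu(X)=1$.

Suppose that the two spaces coincide, and let $u\in\mathcal H$. Choose a bounded $v\in W^{1,p}(X)$ which is not a.e.\ constant, with $|\D v|=0$ if $X$ is not irreducible. Then $u(y)v(x)$ defines an element of $\BL^p(M)$. By \eqref{eq:trace}, $(v(x)-v(x'))u\in W^{1,p}_Z(Y)$ for a.e.\ $(x,x')$. Hence $u\in W^{1,p}_Z(Y)$.

Conversely, suppose that $\mathcal H\subset W^{1,p}_Z(Y)$, and let $f\in\BL^p(M)$. If $X$ is not irreducible, then $f^{(x)}-f^{(x')}\in\mathcal H$ for a.e.\ $(x,x')$, and \eqref{eq:trace} follows.

Now let $X$ be irreducible. No Poincar\'e inequality is available on $X$, so we argue by duality. For $\varphi\in L^\infty(\mu)$ put $u_\varphi:=\int f^{(x)}\varphi(x)\,\d\mu(x)$. By Lemma \ref{le:average}(ii), $u_\varphi\in W^{1,p}(Y)$ and
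\[
|\D u_\varphi|\le\|\varphi\|_\infty\int|\D f^{(x)}|\,\d\mu(x).
\]
Consider the linear space $\mathcal F:=\{\varphi\in L^\infty(\mu):u_\varphi\in W^{1,p}_Z(Y)\}$. By this bound and Lemma \ref{le:closure}, the unit ball of $\mathcal F$ is closed under a.e.\ convergence. Being convex, it is weakly closed in $L^2(\mu)$, and hence weakly$^*$ closed in $L^\infty(\mu)$. By the Krein--\v Smulian theorem, $\mathcal F$ is weakly$^*$ closed.

We claim that any $v\in L^1(\mu)$ which annihilates $\mathcal F$ is constant. On $L^1(\mu)$ consider the seminorm
\[
\mathsf q(h):=\inf_{h'\in W^{1,p}(X)}\Big(\|h-h'\|_1+\||\D h'|\|_p\Big)\le\|h\|_1.
\]
The Hahn--Banach theorem gives $\varphi\in L^\infty(\mu)$ with $\int\varphi v\,\d\mu=\mathsf q(v)$ and $|\int\varphi h\,\d\mu|\le\mathsf q(h)$ for all $h$. For a.e.\ $y$ we then have
\[
|u_\varphi(y)|\le\mathsf q(f^{(y)})\le\big\||\D f^{(y)}|\big\|_{L^p(\mu)}\le w(y)\,\big\||\D f|_w(y,\cdot)\big\|_{L^p(\mu)}.
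\]
Thus $u_\varphi\in\mathcal H$, so $\varphi\in\mathcal F$ and $\mathsf q(v)=0$. Therefore $v$ is an a.e.\ limit of Sobolev functions whose gradients tend to $0$ in $L^p$. By Lemma \ref{le:closure}, all truncations of $v$ have zero gradient. They are constant by irreducibility, which proves the claim.

It follows that $\mathcal F$ contains every bounded function of mean zero. Put $u:=\int f^{(x)}\,\d\mu(x)$. Taking $\varphi=1_Q-\mu(Q)$, we see that $\int_Q(f^{(x)}-u)\,\d\mu(x)\in W^{1,p}_Z(Y)$ for every measurable $Q\subset X$. Hence all integrals of the pairs $(f^{(x)}-u,\,|\D f^{(x)}|+|\D u|)$ lie in $\cC_Z(Y)$. Lemma \ref{le:average}(ii) gives \eqref{eq:trace}.
\end{proof}

The criterion singles out the warping functions for which the measure on the base plays no role. The sufficiency below is a form of the classical fact that $u/{\rm dist}(\cdot,Z)\in L^p$ forces zero boundary values, see e.g.\ \cite{KKM}.
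\begin{corollary}
Let $X$ be irreducible. If $p=\infty$, then $W^{1,p}(M)=\BL^p(M)$. If $p<\infty$, this equality holds for every choice of $\nu$ if and only if
\begin{equation}\label{eq:osgood}
\int_\gamma\frac1w=\infty\qquad\text{for every curve $\gamma$ in $Y$ which meets $Z$.}
\end{equation}
In particular it holds whenever $w$ is locally Lipschitz.
\end{corollary}
\begin{proof}
Let $u$ be Newtonian, with $u=wg$ a.e.\ and $g\in L^p(\nu)$. Along a.e.\ curve, $u$ is continuous, $g$ is integrable and $u=wg$ a.e. If $u$ did not vanish at a point of $Z$ on such a curve, $1/w$ would be integrable on a subcurve through that point, which \eqref{eq:osgood} excludes. If $p=\infty$, we have directly $|u|\le\|g\|_\infty w$ along a.e.\ curve. In both cases $1_\Omega u$ is a Newtonian representative of $u$, so $\mathcal H\subset W^{1,p}_Z(Y)$.

If $p<\infty$ and $\gamma$ violates \eqref{eq:osgood}, take $\nu:=\gamma_\sharp(w^{p-1}(\gamma_s)\,\d s)$. Then $\int w^{-p}\,\d\nu=\int_\gamma1/w<\infty$, so $1\in\mathcal H$. By H\"older's inequality, $\int_\gamma\rho\le\|\rho\|_{L^p(\nu)}(\int_\gamma1/w)^{1-1/p}$ for all Borel $\rho\ge0$. By (S1), every Newtonian representative of $1$ then equals $1$ along $\gamma$. Hence $1\notin W^{1,p}_Z(Y)$.
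\end{proof}

Next we make the criterion explicit in the setting of \cite{GH}. Let $Y=I$ be a non-degenerate closed interval, let $\nu=w_\mm\mathcal L^1$ with $w_\mm\ge0$ continuous, and let $1<p<\infty$. Call a non-degenerate compact interval $J\subset I$ \emph{conducting} if $\int_Jw_\mm^{-1/(p-1)}\,\d t<\infty$. The next lemma is a version of the known description of weighted Sobolev spaces on the line, compare \cite{DMS}.
\begin{lemma}\label{le:conducting}
A property which holds for a.e.\ curve in $(I,\nu)$ holds for the curve running once through any conducting interval. The image of a.e.\ curve is a conducting interval.
\end{lemma}
\begin{proof}
By H\"older's inequality and its converse, $J$ is conducting if and only if $\int_J\rho\,\d t<\infty$ for every Borel $\rho:I\to[0,\infty]$ in $L^p(\nu)$. This gives the first claim.

For the second it suffices to find countably many non-conducting intervals such that every non-conducting interval contains one of them. Let $U$ be the open set of interior points of $I$ near which $w_\mm^{-1/(p-1)}$ is integrable. Take the non-conducting intervals each of whose endpoints is rational or an endpoint of a component of $U$. If $[a,b]$ is non-conducting but all its subintervals with rational endpoints are conducting, then $(a,b)\subset U$ and integrability fails at $a$ or at $b$. That point is an endpoint of a component of $U$, so $[a,b]$ contains a member of our family.
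\end{proof}
Let $J(z)$ denote the union of the conducting intervals containing $z$.
\begin{corollary}\label{cor:interval}
In this setting assume $Z\subset\{w_\mm=0\}$, and put $Z^*:=\{z\in Z:J(z)\ne\emptyset\}$. If $X$ is irreducible, then $W^{1,p}(M)=\BL^p(M)$ if and only if
\begin{equation}\label{eq:test}
\int_{J(z)\cap(z-\delta,z+\delta)}w^{-p}\,\d\nu=\infty\qquad\text{for all }z\in Z^*,\ \delta>0.
\end{equation}
If $X$ is not irreducible, equality holds if and only if $Z^*=\emptyset$.
\end{corollary}
\begin{proof}
Newtonian functions are continuous on conducting intervals. So in either case the stated condition forces a Newtonian $u\in\mathcal H$ to vanish on $Z^*$. By Lemma \ref{le:conducting} and $\nu(Z)=0$, the function $1_\Omega u$ is then a Newtonian representative of $u$. Thus $\mathcal H\subset W^{1,p}_Z(I)$.

Suppose that the condition fails at $z\in Z^*$. For small $\delta$ consider $u(t):=1_{J(z)}(t)(\delta-|t-z|)^+$. It is $1$-Lipschitz on every conducting interval, hence Newtonian, and it belongs to $\mathcal H$. By (S1) and Lemma \ref{le:conducting}, all its Newtonian representatives equal $\delta$ at $z$. So $u\notin W^{1,p}_Z(I)$.
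\end{proof}
For $I=[0,1]$, $w=t^a$ and $w_\mm=t^b$ with $a,b>0$, we have $0\in Z^*$ exactly when $b<p-1$. In that case \eqref{eq:test} fails exactly when $b>ap-1$, as announced in the introduction. For a concrete example, take the surface $\d t^2+t\,\d\theta^2$ with its area measure: the function $\cos\theta$ lies in $\BL^2$ but not in $W^{1,2}$. For $p=2$ and $a=b$ the threshold $a=1$ agrees with the one found by Boscain and Prandi \cite{BP} for the uniqueness of Markovian extensions of the Laplacian on such surfaces.

Finally we return to a general base and consider the auxiliary space of \cite{GH}. Let $K\supset Z$ be closed; in \cite{GH}, $K=\{w_\mm=0\}$. Let $\BL^p_0(M)$ be the closure in $\BL^p(M)$ of the functions which vanish on $U\times X$ for some open $U\supset K$. Call $K$ \emph{polar} if $\nu(K)=0$ and a.e.\ curve in $Y$ avoids $K$.

We shall use the following result of \cite{EP}. On a complete separable space whose balls have finite positive measure, and for $p<\infty$, the capacity
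\[
{\rm Cap}_p(A):=\inf\big\{\|u\|_p^p+\||\D u|\|_p^p:\ u\text{ Newtonian},\ u\ge1\text{ on }A\big\}
\]
of any set $A$ is the infimum of the capacities of the open sets containing it.
\begin{proposition}
Let $p<\infty$, let $\mu$ be finite and let $\nu$ be finite on bounded sets. Then $\BL^p_0(M)\subset W^{1,p}(M)$. Equality holds if and only if $K$ is polar, and in that case both spaces equal $\BL^p(M)$.
\end{proposition}
\begin{proof}
A Newtonian function which is a.e.\ zero on an open set $U$ vanishes in $U$ along a.e.\ curve, so it can be redefined to be $0$ on $U$. Together with Lemma \ref{le:closure}, this shows that almost all slices $f^{(x)}$ of any $f\in\BL^p_0(M)$ lie in $W^{1,p}_K(Y)$. The inclusion follows from Proposition \ref{prop:zero}. If equality holds, then $W^{1,p}_K(Y)$ contains an everywhere positive Lipschitz function, so $K$ is polar by (S1).

Let $K$ be polar. Then $1_K$ is Newtonian with zero norm. Apply the result of \cite{EP} on the support of $\nu$, which contains a.e.\ curve, and extend functions by $1$ outside the support. We get $\chi_n:Y\to[0,1]$, equal to $1$ near $K$, with $\chi_n\to0$ and $|\D\chi_n|\to0$ in $L^p$. For bounded $f\in\BL^p(M)$ we have $|\D(\chi_nf)|_w\le\chi_n|\D f|_w+|f||\D\chi_n|$, so $(1-\chi_n)f\to f$ in $\BL^p(M)$. Bounded functions are dense by truncation.
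\end{proof}
For an interval and $p=2$, the set $\{w_\mm=0\}$ is polar exactly when $\int_J1/w_\mm=\infty$ for every non-degenerate interval $J\subset I$ meeting it. This is the optimal form of the discreteness and linear decay hypotheses of \cite{GH}.

\subsection{Sobolev-to-Lipschitz property}
In this section $\nu$ and $\mu$ have full support, and therefore so does $\mm$.
\begin{definition}[Sobolev-to-Lipschitz constant]
$\SL_p(X)$ is the least $C\ge0$ such that every $f\in W^{1,p}(X)$ with $|\D f|\le1$ has a $C$-Lipschitz representative. It is $\infty$ if there is no such $C$.
\end{definition}
The Sobolev-to-Lipschitz property considered in \cite{GH} is the inequality $\SL_2\le1$. In place of the measured-length condition we use the following consequence of $\SL_p<\infty$. Its proof is a local version of the argument by which Creutz and Soultanis \cite{CS} show that spaces with the Sobolev-to-Lipschitz property are `thick geodesic'.
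\begin{lemma}\label{le:thick}
Let $\SL_p(X)\le C<\infty$. Every $x_0\in X$ has a neighbourhood $U$ with the following property. For $x_1\in U$, $\delta>0$ and any Borel $\rho\ge0$ in $L^p(\mu)$, there is a path $\alpha$ from $B_\delta(x_0)$ to $B_\delta(x_1)$ with
\[
\ell(\alpha)\le C\d_X(x_0,x_1)+\delta,\qquad\int_\alpha\rho<\infty.
\]
\end{lemma}
\begin{proof}
Choose $L>0$ with $\mu(B_{2L}(x_0))<\infty$, and let $U:=\{x:C\d_X(x_0,x)<L\}$. We may assume $C\d_X(x_0,x_1)+\delta<L$. Let $u(x)\in[0,\infty]$ be the infimum of the lengths of the paths $\alpha$ from $B_\delta(x_0)$ to $x$ with $\int_\alpha\rho<\infty$. Each set $\{u<c\}$ is the image of a Borel subset of $C([0,1],X)$ under the endpoint map. It is therefore analytic, and $u$ is measurable.

The function $v:=(L-u)^+$ equals $L$ on $B_\delta(x_0)$, vanishes outside $B_{2L}(x_0)$, and is $1$-Lipschitz along every curve with $\int_\gamma\rho<\infty$. Hence $v\in W^{1,p}(X)$ with $|\D v|\le1$. Its $C$-Lipschitz representative equals $L$ at $x_0$, and so is at least $L-C\d_X(x_0,x_1)$ at $x_1$. Thus some $x\in B_\delta(x_1)$ satisfies $v(x)>L-C\d_X(x_0,x_1)-\delta>0$, which is the claim.
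\end{proof}

The constant $\SL_p$ can be tested locally.
\begin{lemma}\label{le:local}
Suppose that every $x_0\in X$ is the centre of a ball $B_r(x_0)$ of finite measure with the following property: each $v\in W^{1,p}(X)$ with $|\D v|\le1$ and $0\le v\le(r-\d_X(\cdot,x_0))^+$ has a $C$-Lipschitz representative. Then $\SL_p(X)\le C$.
\end{lemma}
\begin{proof}
Let $v\in W^{1,p}(X)$ with $|\D v|\le1$. By truncation we may assume that $v$ is bounded. For $t\in\R$, apply the hypothesis to $(v-t)^+\wedge(r-\d_X(\cdot,x_0))^+$. It shows that $v_t:=(v-t)^+\wedge\frac r2$ has a $C$-Lipschitz representative on $B_{r/2}(x_0)$.

Up to a constant, $v$ is a finite sum of functions $v_t$, so it has a continuous representative on that ball. Since $\mu$ has full support, these local representatives define a continuous function on $X$. Near $x_0$ it coincides with $t+v_t$ for a suitable $t$, so $\lip v(x_0)\le C$. We conclude because $X$ is a length space.
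\end{proof}

Both lemmas apply to $Y$ as well.
\begin{theorem}\label{thm:stl}
Let $p\in[1,\infty]$ and let $\nu,\mu$ have full support. Then
\[
\SL_p(Y\times_wX)=\max\{\SL_p(Y),\SL_p(X)\}.
\]
In particular, the warped product has the Sobolev-to-Lipschitz property if and only if both $(Y,\d_Y,\nu)$ and $(X,\d_X,\mu)$ have it.
\end{theorem}
\begin{proof}
\textbf{Step 1: a continuous representative.} Suppose that $C:=\max\{\SL_p(Y),\SL_p(X)\}$ is finite, and let $f\in W^{1,p}(M)$ with $|\D f|\le1$. By Theorem \ref{thm:warped}, a.e.\ $f^{(x)}$ has a $C$-Lipschitz representative and a.e.\ $f^{(y)}$ has a $Cw(y)$-Lipschitz one. Passing through the point $(y,x')$ and using Fubini's theorem, we get
\begin{equation}\label{eq:rough}
|f(y,x)-f(y',x')|\le Cw(y)\,\d_X(x,x')+C\d_Y(y,y')
\end{equation}
for a.e.\ $(y,x,y',x')$. Hence the means of $f$ over $B_r(y)\times B_r(x)$ converge at every point as $r\downarrow0$, and the limit is a representative of $f$ satisfying \eqref{eq:rough} everywhere. From now on $f$ denotes this representative.

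It does not depend on $x$ over $Z$. For $z\in Z$ we have $|f(y,x)-f(z,x)|\le C\d_Y(y,z)$, so $\lip f\le C$ on $Z$ by \eqref{eq:dist}. In particular $f$ is continuous on $M$. By (S1) there is a Borel $\rho\ge0$ in $L^p(\mm)$ such that $f$ is $1$-Lipschitz along every curve in $M$ with $\int_\gamma\rho<\infty$.

\textbf{Step 2: the sharp constant.} Fix $(y_0,x_0)\in M_0$ and let $(y_1,x_1)$ be close to it, with $y_1\ne y_0$ and $x_1\ne x_0$. For small $\delta>0$ we apply Lemma \ref{le:thick} twice. First we use it on $X$ with the function $x\mapsto\|\rho^{(x)}\|_{L^p(\nu)}$, obtaining a curve $\alpha$. Then we use it on $Y$ with the function $y\mapsto\int_\alpha\rho^{(y)}$, which is in $L^p(\nu)$ by Minkowski's inequality, obtaining a curve $\beta$.

The function $\rho(\beta_s,\alpha_t)$ is integrable on $[0,\ell(\beta)]\times[0,\ell(\alpha)]$. So it is integrable on almost every segment parallel to the diagonal from $(0,0)$ to $(\ell(\beta),\ell(\alpha))$. The image of such a segment is a path in $M$ along which $\rho$ has finite integral, and whose length is at most
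\[
\sqrt{\ell(\beta)^2+(\max w\circ\beta)^2\,\ell(\alpha)^2}.
\]
This number therefore bounds the increment of $f$ along the path. Let the segment tend to the diagonal, and then let $\delta\downarrow0$. By continuity of $f$,
\[
|f(y_1,x_1)-f(y_0,x_0)|\le C\sqrt{\d_Y^2(y_0,y_1)+\bar w^2\,\d_X^2(x_0,x_1)},
\]
where $\bar w$ is the supremum of $w$ on the closed ball of radius $(C+1)\d_Y(y_0,y_1)$ about $y_0$. If $y_1=y_0$ or $x_1=x_0$, the same bound follows from \eqref{eq:rough}.

Since $\bar w\to w(y_0)$ as $y_1\to y_0$, \eqref{eq:freeze} gives $\lip f(y_0,x_0)\le C$. Thus $\lip f\le C$ on the whole length space $M$, and $\SL_p(M)\le C$.

\textbf{Step 3: the converse inequality.} Suppose now that $C:=\SL_p(M)$ is finite. Fix $(y_0,x_0)\in M_0$ and $0<c<w(y_0)$. Choose $r>0$ so that $w\ge c$ on $B_r(y_0)$ and the balls $B_r(y_0)$, $B_{r/c}(x_0)$ have finite measure. Put
\[
\phi:=(r-\d_Y(\cdot,y_0))^+,\qquad\psi:=(r/c-\d_X(\cdot,x_0))^+.
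\]
Let $u\in W^{1,p}(Y)$ and $v\in W^{1,p}(X)$ have gradients at most $1$, with $0\le u\le\phi$ and $0\le v\le\psi$. Consider $f(y,x):=\min\{u(y),cv(x)\}$.

By locality, on $\{u\le cv\}$ we have $|\D_Xf|=0$ and $|\D_Yf|\le1$. On $\{u>cv\}$ we have $|\D_Yf|=0$ and $|\D_Xf|\le c\le w$. Both partial gradients vanish outside the product of the two balls. Moreover $f^{(x)}\in W^{1,p}_Z(Y)$, because $0\le f^{(x)}\le\phi$. By Theorem \ref{thm:warped}, $f\in W^{1,p}(M)$ with $|\D f|\le1$, so $f$ has a $C$-Lipschitz representative.

Take $u=\phi$, restrict to almost every fibre and let $y\to y_0$. This shows that $cv$ has a $Cw(y_0)$-Lipschitz representative. By Lemma \ref{le:local}, $\SL_p(X)\le Cw(y_0)/c$, and letting $c\uparrow w(y_0)$ we get $\SL_p(X)\le C$.

In the same way, taking $v=\psi$ and letting $x\to x_0$ shows that $u$ has a $C$-Lipschitz representative. If $Z=\emptyset$, Lemma \ref{le:local} gives $\SL_p(Y)\le C$. If $Z\ne\emptyset$, then $\mu$ is finite, and any $u\in W^{1,p}(Y)$ with $|\D u|\le1$ is a Sobolev function on $M$ with gradient at most $1$. Restricting its $C$-Lipschitz representative to almost any $Y\times\{x\}$ gives $\SL_p(Y)\le C$ again.
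\end{proof}

For an interval the condition on the base is explicit.
\begin{corollary}
Let $1<p<\infty$, let $Y=I$ be a non-degenerate closed interval, and let $\nu=w_\mm\mathcal L^1$ with $w_\mm\ge0$ continuous and positive on a dense set. If $w_\mm^{-1/(p-1)}$ is locally integrable in the interior of $I$, then $\SL_p(M)=\max\{1,\SL_p(X)\}$. Otherwise $\SL_p(M)=\infty$.

In particular, $I\times_wX$ has the Sobolev-to-Lipschitz property if and only if $X$ has it and $1/w_\mm$ is locally integrable in the interior of $I$.
\end{corollary}
\begin{proof}
In the first case every compact interval in the interior of $I$ is conducting, so $\SL_p(I)=1$ by Lemma \ref{le:conducting}. In the second case there is an interior point $z$ such that, say, no interval $[z,z+\delta]$ is conducting. The function $1_{\{t\le z\}}(1-|t-z|)^+$ is then $1$-Lipschitz on every conducting interval, hence Sobolev with gradient at most $1$. It has no continuous representative, so $\SL_p(I)=\infty$. Apply Theorem \ref{thm:stl}.
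\end{proof}

\end{document}
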